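\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\Fu}{\mathcal F^{u}}
\newcommand{\Fs}{\mathcal F^{s}}
\newcommand{\PH}{\operatorname{PH}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Trapping regions and robust minimality]{On trapping regions and robust minimality in the $C^r$ topology for partially hyperbolic diffeomorphisms with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $C^r$ partially hyperbolic diffeomorphisms, $2\le r\le\infty$, whose center bundle is one-dimensional and carries an invariant orientation. We prove that each element of a $C^r$-open and dense subset either has a trapping region or has both strong foliations robustly minimal, and so is robustly mixing. Crovisier and Potrie obtained such a dichotomy in the $C^1$ topology and asked for its $C^r$ version. We assume neither dynamical coherence nor preservation of a volume.
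\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ is \emph{transitive} if some forward orbit is dense. The simplest obstruction is a \emph{trapping region}: an open set $U\neq\emptyset,M$ with $f(\overline U)\subset U$. By Conley's theory, $f$ has no trapping region exactly when it is \emph{chain transitive}, that is, when any two points are joined by pseudo-orbits with arbitrarily small jumps. Bonatti and Crovisier \cite{BC} proved that a $C^1$-generic chain transitive diffeomorphism is transitive.

One would like to replace ``generic'' by ``open and dense'', and $C^1$ by $C^r$. The natural class in which to try is the following one, which contains the robustly transitive examples of Ma\~n\'e and many of those of Bonatti and D\'iaz \cite{BD}.

\begin{definition}
A diffeomorphism $f$ is \textbf{partially hyperbolic with one-dimensional center} if there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles with $\dim E^c=1$, a Riemannian metric and $\lambda<1$ such that
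\begin{equation}\label{ph}
\|Df|E^s_x\|<\lambda\min\{1,a(x)\},\qquad \max\{1,a(x)\}<\lambda\, b(x)
\end{equation}
for all $x$, where $a(x)=\|Df|E^c_x\|$ and $b(x)=\|(Df|E^u_x)^{-1}\|^{-1}$.
\end{definition}

By \cite{Go} this agrees with the usual definition. We write $\PH^r_+(M)$ for the set of such $C^r$ diffeomorphisms which preserve an orientation of $E^c$. It is $C^1$-open.

The bundles $E^s$ and $E^u$ are tangent to the strong foliations $\Fs$ and $\Fu$. A foliation is \emph{minimal} if all its leaves are dense. Minimality of either strong foliation makes $f$ topologically mixing. An \emph{unstable lamination} is a nonempty compact $f$-invariant union of leaves of $\Fu$. It is \emph{$f$-minimal} if it contains no smaller one, and we call $\Fu$ $f$-minimal if $M$ is. Stable laminations are defined in the same way.

Bonatti, D\'iaz and Ures \cite{BDU} obtained minimal strong foliations $C^1$-open and densely among diffeomorphisms already known to be robustly transitive. Recently Crovisier and Potrie removed that assumption.

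\begin{theorem}[\cite{CP}, Theorems A and C]\label{cp}
There is a $C^1$-open and dense set of partially hyperbolic diffeomorphisms with one-dimensional center, each element of which either has a trapping region, or is a transitive Anosov diffeomorphism, or has both strong foliations robustly minimal.
\end{theorem}

They ask whether their results hold in the $C^r$ topology \cite[Question 1]{CP}. Their proof uses the connecting lemma of \cite{BC}, the perturbations of \cite{CPS} and the hyperbolicity of $C^1$-generic systems without heterodimensional cycles on a quasi-attractor. These are $C^1$ techniques.

In higher regularity several pieces of the picture are known. Gan and Shi \cite{GS} proved the $C^r$ closing lemma for one-dimensional center, and Shi and Wang \cite{SW} closed pseudo-orbits of certain dynamically coherent systems. Avila, Crovisier and Wilkinson \cite{ACW} deduce minimality from a transversality condition together with the center expansion property SH of Pujals and Sambarino \cite{PS}; this applies in particular to Anosov systems. Tsujii and Zhang \cite{TZ} found robustly transitive time-one maps of Anosov flows, so in high regularity the center can be neutral. For semigroups of circle diffeomorphisms an analogue of the dichotomy is due to Kleptsyn, Kudryashov and Okunev \cite{KKO}.

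Rocha and Tahzibi \cite{RT} used unstable laminations for a different purpose.

\begin{theorem}[\cite{RT}]
Let $f$ be a $C^2$ dynamically coherent partially hyperbolic diffeomorphism of $\mathbb T^3$ with compact center leaves. If some periodic center leaf carries a Morse--Smale dynamics with one sink and one source, then $f$ has exactly two ergodic measures of maximal entropy or an invariant $su$-torus.
\end{theorem}

The supports of their center-contracting measures are unstable laminations. Each of them meets the periodic leaf and therefore contains a periodic point, and one which misses the sink forces joint integrability of $E^s$ and $E^u$. Thus laminations are controlled by periodic points, unless integrability occurs. This is useful for $C^r$ perturbations, because a hyperbolic periodic point has a continuation while a lamination has none. In Theorem \ref{tri} we prove a similar statement for systems without compact center leaves, where a third alternative appears. In Theorem \ref{main} we use it to obtain the $C^r$ dichotomy in $\PH^r_+(M)$.

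\section{Statement of results}

Throughout, $2\le r\le\infty$, and a property is \emph{robust} if it holds on a $C^r$-neighborhood.

\begin{theorem}\label{main}
There is a $C^r$-open and dense subset of $\PH^r_+(M)$ whose elements satisfy exactly one of the following:
\begin{enumerate}
\item $f$ has a trapping region;
\item both $\Fs$ and $\Fu$ are robustly minimal, and so $f$ is robustly topologically mixing.
\end{enumerate}
\end{theorem}

\begin{corollary}
Among the robustly chain transitive elements of $\PH^r_+(M)$, and in particular among the robustly transitive ones, both strong foliations are minimal on a $C^r$-open and dense set.
\end{corollary}

\begin{remark}
Theorem \ref{main} answers the question of \cite{CP} for the dichotomy of Theorem \ref{cp}, under the orientation hypothesis. That hypothesis is not made in \cite{CP}, and it is essential in our proof of Theorem \ref{connect}. We do not treat the conservative statements of \cite{CP}, nor their description of the laminations inside a trapping region.
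\end{remark}

The proof rests on three results of independent interest. Distinct points $x,y$ of one stable leaf form an \emph{integrable pair} if the stable holonomy from $x$ to $y$ sends a neighborhood of $x$ in $\Fu(x)$ into the local unstable leaf of $y$. Such pairs play the role of the $su$-torus of \cite{RT}.

\begin{theorem}\label{tri}
Let $\Lambda$ be an $f$-minimal unstable lamination of $f\in\PH^2_+(M)$. Then at least one of the following holds:
\begin{enumerate}
\item $\Lambda$ contains a periodic point;
\item $\Lambda$ contains an integrable pair;
\item the union of the stable leaves through $\Lambda$ has nonempty interior.
\end{enumerate}
\end{theorem}

No expansion or contraction of the center is assumed here. The second alternative can be removed by perturbation. In the $C^1$ topology this goes back to \cite{CPS}.

\begin{theorem}\label{nji}
A $C^r$-generic $f\in\PH^r_+(M)$ has no integrable pair.
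\end{theorem}

The other two alternatives are exploited through a connecting lemma for pseudo-orbits. An \emph{unstable disc} is a ball in a leaf of $\Fu$, and similarly for stable discs.

\begin{theorem}\label{connect}
Let $f\in\PH^r_+(M)$ be chain transitive and let $O$ be a finite, possibly empty, union of hyperbolic periodic orbits. There is a neighborhood $U$ of $O$ such that, for every unstable disc $D$ and stable disc $D'$ of $f$, there are $g$ arbitrarily $C^r$-close to $f$ with $g=f$ on $U$ and $g^n(D)\cap D'\ne\emptyset$ for some $n\ge1$.
\end{theorem}

Together these show that a generic robustly chain transitive diffeomorphism has no proper lamination. To make this robust we separate two cases:
\begin{itemize}
\item periodic points with contracting and with expanding center coexist;
\item one of the two types is robustly absent.
\end{itemize}
In the first case we create the property SH. In the second we do not know whether $f$ is Anosov, and we use instead a uniform version of Theorem \ref{tri}.

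\begin{question}
Does Theorem \ref{connect} hold when $f$ preserves no orientation of $E^c$?
\end{question}

\section{Center arcs and unstable laminations}

Fix $f\in\PH^2_+(M)$. Constants are uniform on a $C^2$-neighborhood of $f$, and $C$ may change from line to line. We take $\lambda>1/2$, and $\Gamma\ge2$ is a Lipschitz constant for $f^{\pm1}$. Put $a_n(x)=\prod_{i<n}a(f^ix)$ and $b_n(x)=\prod_{i<n}b(f^ix)$.

For $*=s,u$, let $d_*$ be the leaf distance and $\mathcal F^*_t(x)$ the closed $d_*$-ball of radius $t$. For a set $A$, put $\mathcal F^*_t(A)=\bigcup_{x\in A}\mathcal F^*_t(x)$. We multiply the metric by a large constant, so that the plaques $\mathcal F^*_{\loc}=\mathcal F^*_{10}$ are almost flat and $d_*\le\lambda^{-1/2}d$ on them. A \emph{center arc} is a $C^1$ arc $\gamma$ tangent to $E^c$, and $|\gamma|$ is its length. Center arcs exist and can be prolonged, by Peano's theorem, but need not be unique.

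\subsection{Local geometry}
We use the following standard facts.

\begin{itemize}
\item[P1.] The bundles are $\alpha$-H\"older for some $0<\alpha<1$, and for nearby $x,x'$ each point of $\mathcal F^*_1(x)$ lies within $Cd(x,x')^\alpha$ of $\mathcal F^*_2(x')$ (see \cite{PSW}).

\item[P2.] For a short center arc $\gamma$, the set $\Fs_{\loc}(\gamma)$ is a $C^1$ disc tangent to $E^s\oplus E^c$ (see \cite{BBI}). It contains a center arc through each of its interior points, and it meets an unstable plaque at most once. The same holds with $s$ and $u$ exchanged.

\item[P3.] Consider a configuration of size $O(t)$ made of center arcs, plaques and discs as in P2. By continuity of the splitting, after rescaling by $1/t$ it is $C^1$-close, as $t\to0$, to a configuration of affine pieces parallel to the splitting at one point. So lengths and transverse intersections are those of the affine model, up to $o(t)$.

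\item[P4.] Let $R_0=(1-\lambda)^{-1}$. There is $K_0\geq1$ with the following properties. If $f^ny\in\Fu_{R_0}(f^nx)$, then $a_l(y)/a_l(x)$ and $b_l(y)/b_l(x)$ lie in $[K_0^{-1},K_0]$ for $0\le l\le n$. If $y\in\Fs_1(x)$, this holds for all $l\ge0$. The quotients tend to $1$ uniformly as the leaf distance in the hypothesis tends to $0$. In particular, for $t\le1$,
$$f^{-n}(\Fu_t(f^nx))\subset\Fu_{K_0t/b_n(x)}(x).$$

\item[P5.] Suppose that $S=\sum_{l\le n}(t\,a_l(x))^\alpha$ is small. Then $a_l/a_l(x)$ and $b_l/b_l(x)$, $l\le n$, are $e^{O(S)}$ on every center arc through $x$ of length at most $t$.
\end{itemize}

The last two are the usual distortion estimates. For P5 one checks by induction that the $l$-th image of the arc has length at most $2t\,a_l(x)$.

\begin{lemma}\label{hol}
Let $H$ be the stable holonomy between two center arcs of a disc as in P2, and suppose $d_s(p,Hp)\le\sigma$ for all $p$. Then $H$ and $H^{-1}$ are $(1+o(1))$-Lipschitz as $\sigma\to0$.
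\end{lemma}

\begin{proof}
It is enough to compare $|I|$ and $|H(I)|$ for subarcs with $|I|\le\sigma$. Put $\sigma_j=\max_{p\in I}d_s(f^jp,f^jHp)\le\lambda^j\sigma$. As long as $|f^jI|<\sigma_j$, each iterate multiplies $|f^jI|/\sigma_j$ by at least $\lambda^{-1}$. So there is a first $n$ with $|f^nI|\ge\sigma_n$. For $j\le n$ the set $f^j(I\cup H(I))$ has diameter at most $C\lambda^j\sigma$. Hence $a_n$ is constant on $I\cup H(I)$ up to a factor $1+o(1)$. Finally, $|f^nH(I)|=(1+o(1))|f^nI|$ by P3.
\end{proof}

\subsection{Center derivatives on a lamination}
We call a hyperbolic periodic point \emph{center-contracting} or \emph{center-expanding} according to its multiplier along $E^c$.

\begin{lemma}\label{nest}
Let $\Lambda$ be an unstable lamination and $e\in\{1,-1\}$. Suppose that for each $x\in\Lambda$ there are $x'\in\Fu_1(x)$ and $n\ge1$ with $a_n(x')^e>2K_0$. Then there are $c,\chi>0$ such that every $\Fu_{R_0}(x)$, $x\in\Lambda$, contains a point $z$ with
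$$a_n(f^mz)^e\ge c\exp(\chi n)\qquad\text{for all }m,n\ge0.$$
If $\Lambda=M$, this holds with the same constants for all nearby diffeomorphisms.
\end{lemma}

\begin{proof}
The hypothesis is open in $x$ and $f$, so by compactness $n$ may be taken bounded. Starting with $x_0=x$, choose $x_j',n_j$ for $x_j$ and put $x_{j+1}=f^{n_j}x_j'$. The points $f^{-(n_0+\dots+n_j)}x_{j+1}$ converge to some $z\in\Fu_{R_0}(x)$, and $f^{n_0+\dots+n_j}z\in\Fu_{R_0}(x_{j+1})$. By P4, each of these blocks of bounded length contributes a factor at least $2$ along the orbit of $z$.
\end{proof}

\begin{corollary}\label{floor}
If an unstable lamination $\Lambda$ has no center-contracting periodic point, it contains a disc $D_0=\Fu_1(x)$ on which $a_n\ge(2K_0)^{-1}$ for all $n\ge0$.
\end{corollary}

\begin{proof}
Otherwise Lemma \ref{nest} applies with $e=-1$. The $\omega$-limit set of $z$ is then a hyperbolic set with stable bundle $E^s\oplus E^c$. Let $y$ be a recurrent point in it. By Anosov's closing lemma, $y$ is a limit of center-contracting periodic points $p$ with stable manifolds of uniform size. So $\Fu_1(y)\subset\Lambda$ meets the stable manifold of such a $p$, and $p\in\Lambda$.
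\end{proof}

\subsection{Crossings}
We say that $(x,y)$ is a \emph{crossing pair} if there are open sets $B\ni x$ and $B'\ni y$ such that, for $f$ and for all nearby diffeomorphisms,
\begin{equation}\label{cross}
\Fu_1(x')\cap\Fs_1(\Fu_1(y'))\ne\emptyset\qquad\text{for all }x'\in B,\ y'\in B'.
\end{equation}
Take a disc transverse to $E^s$ which contains $\Fu_1(y)$ as a hypersurface. Suppose that a stable holonomy of length at most $1/2$ sends a small unstable disc around $x$ to a subset of it which meets both sides of $\Fu_1(y)$. Then $(x,y)$ is a crossing pair, by connectedness and continuity.

We use one non-perturbative result of Crovisier and Potrie. In their terms, the first hypothesis is strong non-joint integrability and the conclusion is part of transversality.

\begin{theorem}[\cite{CP}, Theorem 4.7]\label{cptrans}
Let $\Lambda$ be an $f$-minimal unstable lamination with no integrable pair and no periodic point. For every small $\varepsilon>0$ there are points $x\neq y$ of $\Lambda$, in one local stable leaf, such that the stable holonomy sends $\Fu_\varepsilon(x)$ to a set meeting both sides of the local unstable leaf of $y$.
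\end{theorem}

After a bounded number of iterates the holonomy has length at most $1/2$. So such a $\Lambda$ contains a crossing pair.

Also, if $f$ has no integrable pair, then $M$ contains a crossing pair. Indeed, take nearby points $x\ne y$ on a stable plaque. Some point of $\Fu(x)$ near $x$ projects strictly to one side of $\Fu_1(y)$. It suffices to move $x$ slightly towards the other side.

We call an unstable lamination $\Lambda$ \emph{$(N,\eta)$-crossing} if for each $x\in\Lambda$ there are $0\le i,j\le N$ such that
$$f^i(\Fu_1(z))\cap\Fs_1\big(f^j(\Fu_1(x))\big)\ne\emptyset\qquad\text{for all $z\in M$ with }d(z,x)<\eta.$$

\begin{lemma}\label{unif}
An $f$-minimal unstable lamination $\Lambda$ containing a crossing pair is $(N,\eta)$-crossing for some $N,\eta$. If $\Lambda=M$, then every unstable lamination of every nearby diffeomorphism is $(N,\eta)$-crossing.
\end{lemma}

\begin{proof}
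The forward iterates of an unstable disc in $\Lambda$ accumulate on an unstable lamination, hence on all of $\Lambda$. So for $x\in\Lambda$ there are $i,j$ with $\lambda^i,\lambda^j<1/2$ such that $f^i(\Fu_{1/2}(x))$ meets $B$ and $f^j(\Fu_{1/2}(x))$ meets $B'$. Both conditions are open in $x$ and $f$. Now use compactness and \eqref{cross}.
\end{proof}

The next lemma is a variant of the finiteness arguments of \cite{CPS,ACW}.

\begin{lemma}\label{minimal}
If $\Fu$ is $f$-minimal and there is a crossing pair, then $\Fu$ is minimal.
\end{lemma}

\begin{proof}
As above, there is $N$ such that every $\Fu_1(x)$ has an iterate of order at most $N$ meeting $B$, and another meeting $B'$. Let $Z,Z'$ be minimal among the nonempty compact unions of unstable leaves, with no invariance required. Apply \eqref{cross} to iterates of $f^{-n}Z$ and $f^{-n}Z'$, and then apply $f^n$. We get $d(f^iZ,f^jZ')\le\lambda^n$ for some $0\le i,j\le N$. Letting $n\to\infty$ gives $f^iZ=f^jZ'$ for some such $i,j$.

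So there are finitely many minimal sets. They are pairwise disjoint, and their union is an unstable lamination, hence equal to $M$. As $M$ is connected, there is only one.
\end{proof}

\section{Proof of results}

\subsection{Proof of Theorem \ref{tri}}
Crossings allow us to place two images of a short center arc end to end, modulo stable holonomy. The use of crossings to build chains along the center comes from \cite{ACW}, where center expansion makes the chains long. Here the growth comes from repeated doubling, and Corollary \ref{floor} prevents the dynamics from undoing it.

Let $\mathcal C(x,\ell)$ be the set of positively oriented center arcs of length $\ell$ which start on $\Fu_\ell(x)$.

\begin{lemma}[Doubling]\label{double}
Given $N,\eta$, there are $\kappa,\ell_*>0$ and a nondecreasing function $\psi$, with $\psi(\ell)\to0$ as $\ell\to0$, having the following property. Let $\Lambda$ be $(N,\eta)$-crossing, $x\in\Lambda$ and $\ell\le\ell_*$. Then there are $n\ge1$, $X\in\Lambda$ and $L\le\psi(\ell)$ such that:
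\begin{enumerate}
\item each $x'\in f^{-n}(\Fu_L(X))$ lies in $\Fu_\ell(x)$ and satisfies $L\ge(1+\kappa)\ell\,a_n(x')$;
\item each arc of $\mathcal C(X,L)$ is a concatenation of two arcs, each of which is the image of an initial subarc of a member of $\mathcal C(x,\ell)$ under a map $H\circ f^m$. Here $m\ge1$, $H$ is the identity or a stable holonomy of length at most $\psi(\ell)$, and $H\circ f^m$ multiplies lengths by at most $L/((1+\kappa)\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All terms $o(1)$ refer to $\ell\to0$ and are uniform. Put
$$K=2K_0^3\Gamma^{2N},\qquad \tau=1-\frac1{2K},\qquad\kappa=\frac1{8K}.$$

\emph{Step 1: a crossing at a prescribed height.} Let $k$ be the first integer with $\ell\,b_k(x)\ge8K_0$. Then $k\to\infty$ as $\ell\to0$. For $l\le k$, \eqref{ph} gives
$$\ell\,a_l(x)\le\lambda^l\ell\,b_l(x)\le\lambda^k\ell\,b_k(x)\le C\lambda^k.$$
Hence $\sum_{l\le k}(\ell\,a_l(x))^\alpha=o(1)$, and P5 applies at $x$.

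Let $z$ be the end point of a positive center arc $\beta$ of length $\tau\ell$ starting at $x$. Then $d(f^kz,f^kx)<\eta$. The crossing property at $f^kx$ gives $i,j\le N$ and points $z_1\in f^{-k}(\Fu_1(f^kz))$ and $y_1\in f^{-k}(\Fu_1(f^kx))$ with
$$f^{k+i}z_1\in\Fs_1(f^{k+j}y_1).$$
By P4 and P5, $y_1\in\Fu_{\ell/8}(x)$ and $z_1\in\Fu_{\ell/4}(z)$. Prolong $\beta$ on both sides and apply P2 and P3 in $\Fu_{\loc}(\beta)$. We find a positive center arc of length $(\tau+o(1))\ell$ from a point $x_1\in\Fu_{\ell/2}(x)$ to $z_1$. By P4 and P5 again,
\begin{equation}\label{ratio}
K^{-1}\le a_{k+i+l}(z_1)/a_{k+j+l}(y_1)\le K\qquad\text{for all }l\ge0.
\end{equation}

\emph{Step 2: waiting for the stable distance to decrease.} Let $l_0$ be the first $l\ge0$ with
$$d_s(f^{k+i+l}z_1,f^{k+j+l}y_1)\le\ell\,a_{k+i+l}(z_1).$$
It exists, since the left side is at most $K_0\lambda^la_l(f^{k+i}z_1)$. For $l\le l_0$ we have
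$$\ell\,a_{k+i+l}(z_1)\le C\min\{\lambda^l,\Gamma^l\lambda^k\}.$$
Put $n=k+i+l_0$ and $n'=k+j+l_0$. This bound, Step 1 and \eqref{ratio} give
\begin{equation}\label{sum}
\sum_{l\le n}(\ell\,a_l(z_1))^\alpha+\sum_{l\le n'}(\ell\,a_l(y_1))^\alpha=o(1).
\end{equation}
Define
\begin{gather*}
X=f^nx_1,\qquad Y=f^{n'}y_1,\qquad \ell'=\ell\,a_n(z_1),\qquad\ell''=\ell\,a_{n'}(y_1),\\
L=\Big(1+\frac1{4K}\Big)\max\{\ell',\ell''\}.
\end{gather*}
Then $L=o(1)$. By \eqref{ratio} and the choice of $\tau$,
\begin{equation}\label{room}
\tau\ell'+\ell''\ge L+\frac1{4K}\max\{\ell',\ell''\}.
\end{equation}
One goes from $X$ to $Y$ along a positive center arc of length $(\tau+o(1))\ell'$, followed by a stable path of length at most $\ell'$.

By P4, the set $f^{-n}(\Fu_{2L}(X))$ lies within $C\lambda^n\ell$ of $x_1$ in its leaf, and so is contained in $\Fu_\ell(x)$. By \eqref{sum}, P4 and P5, we have $a_n=(1+o(1))\ell'/\ell$ on every center arc of length $\ell$ starting on this set. This proves (1). The same statements hold for $f^{-n'}(\Fu_{2L}(Y))$, with $n'$ and $\ell''$ in place of $n$ and $\ell'$.

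\emph{Step 3: concatenation.} Let $\gamma\in\mathcal C(X,L)$. By P3, the disc $\Fs_{\loc}(\gamma)$ meets $\Fu_{2L}(Y)$ at a point $Y'$. The stable plaque of $Y'$ cuts $\gamma$ into an initial arc $\gamma_1$ of length $\tau\ell'+o(L)$ and a final arc $\gamma_2$. By Step 2, $f^{-n}\gamma_1$ starts on $\Fu_\ell(x)$ and has length $(\tau+o(1))\ell<\ell$.

In the same disc, slightly enlarged, take a center arc $\gamma_2'$ starting at $Y'$ which a stable holonomy $H$ sends onto $\gamma_2$. The length of $H$ is $O(L)$. By Lemma \ref{hol} and \eqref{room}, $|\gamma_2'|\le(1-\frac1{4K}+o(1))\ell''$. So $f^{-n'}\gamma_2'$ also starts on $\Fu_\ell(x)$ and has length less than $\ell$. On these two arcs, $f^n$ and $H\circ f^{n'}$ multiply lengths by at most
$$(1+o(1))\frac{\max\{\ell',\ell''\}}{\ell}\le \frac{L}{(1+\kappa)\ell}.$$
This proves (2).
\end{proof}

\begin{proposition}\label{fill}
Given $N,\eta$ there is $\delta>0$, uniform near $f$, with the following property. Let $\Lambda$ be an $(N,\eta)$-crossing unstable lamination without center-contracting periodic points, and let $D_0\subset\Lambda$ be the disc of Corollary \ref{floor}. Then:
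\begin{enumerate}
\item $\Fs_2(\Lambda)$ contains a ball of radius $\delta$;
\item every open invariant union of stable leaves which meets $D_0$ contains a ball of radius $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Reduce $\ell_*$ so that $\lambda+\psi(\ell_*)\le1$ and the errors in P3 are small at scale $\ell_*$. There is then $\delta>0$ such that, for every $X$,
\begin{equation}\label{ball}
\bigcup_{\gamma\in\mathcal C(X,\ell_*)}\Fs_1(\gamma)\quad\text{contains a ball of radius }\delta.
\end{equation}
Indeed, let $w$ be near the midpoint of a member of $\mathcal C(X,\ell_*)$. The stable saturation of a center arc through $w$ meets $\Fu_{\ell_*}(X)$. Inside this disc, a center arc issuing from the intersection point reaches the stable plaque of $w$ within length $\ell_*$.

Take $x_0$ in the interior of $D_0$ and $\ell_0$ small. Apply Lemma \ref{double} repeatedly to get pairs $(x_m,\ell_m)$, stopping as soon as $\ell_m>\ell_*$. By item (1) of that lemma and induction,
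$$\ell_m\,a_l(x')\ge(1+\kappa)^m\frac{\ell_0}{2K_0}\qquad\text{for all }x'\in\Fu_{\ell_m}(x_m),\ l\ge0.$$
Taking $l=0$, we see that the process stops at some step $m$, with $\ell_*<\ell_m\le\psi(\ell_*)$. Since $\ell_{j+1}\le\psi(\ell_j)$, this $m$ tends to infinity as $\ell_0\to0$.

The maps $H\circ f^{j}$ of the lemma send points of $\Fs_1(\Lambda)$ into $\Fs_1(\Lambda)$. By item (2) and induction, every arc of $\mathcal C(x_m,\ell_m)$ splits into subarcs of length at most $(1+\kappa)^{-m}\ell_m$ whose initial points lie in $\Fs_1(\Lambda)$. Let $\ell_0\to0$ and take a limit of the balls given by \eqref{ball}. By continuity of $\Fs$, the limit ball lies in $\Fs_2(\Lambda)$. This proves (1).

For (2), call the open set $W$. Choose $x_0\in W$, and $\ell_0$ so small that $W$ contains all arcs of $\mathcal C(x_0,\ell_0)$. By induction it contains all arcs of $\mathcal C(x_m,\ell_m)$, and \eqref{ball} applies.
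\end{proof}

To finish the proof of Theorem \ref{tri}, suppose its first two alternatives fail. By Theorem \ref{cptrans} and Lemma \ref{unif}, $\Lambda$ is $(N,\eta)$-crossing. Proposition \ref{fill}(1) gives the third alternative. \qed

\subsection{Proof of Theorem \ref{nji}}
We use a parameter count, in the spirit of the prevalence arguments for accessibility in \cite{LZ}. Pairs of points form a finite-dimensional space, while integrability imposes arbitrarily many conditions.

Work in a neighborhood on which the constants of Section 3 are uniform. For $\varepsilon>0$, let $\mathcal I_\varepsilon$ be the set of $g$ in it for which there are $x,y$ with this property: for every $z\in\Fu_\varepsilon(x)$, the plaque $\Fs_1(z)$ meets $\Fu_1(y)$ at a point $w(z)$ with $d(z,w(z))\ge\varepsilon$. This set is closed. Iterating an integrable pair forward shows that any $g$ having one belongs to some $\mathcal I_\varepsilon$. By Baire's theorem it suffices to approximate a given $f$ by elements of the complement of $\mathcal I_\varepsilon$ in the $C^k$ topology, for each finite $2\le k\le r$.

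Let $\nu=\dim M$ and fix an integer $P>2\nu(\nu+k+2)/\alpha^2$. For a large integer $m$ put
$$\vartheta=\lambda^m,\quad\rho=\Gamma^{-2m},\quad h=\rho^{k+1},\quad \zeta=(\rho^{\nu+1}h)^{1/\alpha^2},\quad T=\Big\lceil\frac{\log\zeta}{\log\lambda}\Big\rceil.$$
As $m\to\infty$ we have $\rho=o(\vartheta)$, $T=O(m)$ and $\rho^P\zeta^{-2\nu}\to0$.

A \emph{test configuration} for $g$ consists of points $z_j,w_j$, $1\le j\le P$, such that:
\begin{itemize}
\item[T1.] $z_j\in\Fu_{2\vartheta}(z_1)$, $w_j\in\Fs_\vartheta(z_j)\cap\Fu_{1/2}(w_1)$, and $\Fu_{4\vartheta}(z_1)\subset\Fs_\vartheta(\Fu_{1/2}(w_1))$;
\item[T2.] the points $g^nz_l$ and $g^nw_l$, with $|n|\le T$ and $l\le P$, are at distance at least $5\rho$ from $z_j$, with the sole exception of $g^0z_j$.
\end{itemize}

\begin{lemma}\label{test}
For $m$ large, every $g\in\mathcal I_\varepsilon$ has a test configuration.
\end{lemma}

\begin{proof}
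After $m$ iterates we have an unstable disc $\Delta$ of radius $1$ and a continuous map $w$ from $\Delta$ into one unstable plaque, with $w(z)\in\Fs_\vartheta(z)$ and $d(z,w(z))\ge10\rho$.

Fix $n_0$ with $\lambda^{-n_0}\ge20n_0$, and let $Q$ be any ball of radius $3\vartheta$. We claim that each unstable disc of radius $20n_0\vartheta$ contains a point with no positive iterate in $Q$. Each of the sets $g^{-i}Q$, $1\le i\le n_0$, meets the disc in a set of diameter at most $6\vartheta$. So some subdisc of radius $\vartheta$ misses them all. Its $n_0$-th image contains a disc of radius $20n_0\vartheta$, and we repeat. This proves the claim.

Fix $n_1$ with $\lambda^{-n_1}\ge200Pn_0$, and put $A=10\Gamma^{n_1}$. Since $g^{-n}$ contracts unstable plaques, the points $p$ of a plaque with $d(g^{-n}p,p)\le A\vartheta$ form a set of diameter $O(\vartheta)$, for each $n\ge1$. The preimage under $w$ of such a set also has diameter $O(\vartheta)$. As $T\vartheta\to0$, there is $z^*$ within $1/2$ of the center of $\Delta$ such that
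\begin{equation}\label{nonret}
d(g^{-n}p,p)>A\vartheta\qquad\text{for }p\in\{z^*,w(z^*)\},\ 1\le n\le T.
\end{equation}

Let $Q=B(z^*,3\vartheta)$. In $\Fu_\vartheta(z^*)$ take $P$ discs of radius $\vartheta/(10P)$, at mutual distances at least $\vartheta/(10P)$. By \eqref{nonret}, their iterates of orders $1,\dots,n_1$ miss $Q$. Applying the claim to their $n_1$-th images, we find in the $j$-th disc a point $z_j$ with no positive iterate in $Q$. Put $w_j=w(z_j)$. Then T1 holds.

For T2, note that $B(z_j,5\rho)\subset B(z^*,2\vartheta)$. The positive iterates of $z_l$ and $w_l$ miss the latter ball by construction. The negative ones, up to order $T$, miss it by \eqref{nonret}, since they stay within $5\vartheta$ of those of $z^*$ or $w(z^*)$. For $n=0$ use $d(z_j,w_j)\ge10\rho$, the spacing of the discs, and the transversality of $E^s$ and $E^u$.
\end{proof}

Let $V$ be a smooth vector field transverse to $E^s\oplus E^u$, with flow $\phi^t$. Cover $M$ by balls $B(p_i,\rho)$, $1\le i\le I\le C\rho^{-\nu}$, whose doubles have bounded overlap. Take smooth functions $\chi_i$ equal to $1$ on $B(p_i,\rho)$, supported in $B(p_i,2\rho)$, with $C^k$ norm $O(\rho^{-k})$. For $t\in[0,h]^I$ define
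$$\Phi_t(p)=\phi^{\sum_it_i\chi_i(p)}(p),\qquad g_t=f\circ\Phi_t.$$
Then $g_t\to f$ in $C^k$ as $m\to\infty$, uniformly in $t$.

Fix also a $\zeta$-dense set with $O(\zeta^{-\nu})$ points. A \emph{label} of a test configuration consists of indices $i_1,\dots,i_P$ with $d(z_j,p_{i_j})\le\rho$, and of two points of this set within $\zeta$ of $z_1$ and $w_1$ respectively. The indices are distinct by T2. There are $O(\rho^{-\nu P}\zeta^{-2\nu})$ labels.

\begin{lemma}\label{slice}
Suppose $g=g_t$ and $g'=g_{t'}$ have test configurations with a common label, and that $t_i=t_i'$ for $i\notin\{i_1,\dots,i_P\}$. Then $|t_{i_j}-t'_{i_j}|\le C\rho^{\nu+1}h$ for all $j$.
\end{lemma}

\begin{proof}
Call the configurations $(z_j,w_j)$ and $(z_j',w_j')$. In this proof all plaques and center arcs are those of $g'$. The two maps agree outside $\bigcup_jB(z_j,3\rho)$. By T2, their first $T$ backward iterates agree at $z_j$ and $w_j$, and their first $T$ forward iterates agree at $gz_j$ and at $gw_j=g'w_j$.

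We first show that $z_j$ is within $C\zeta$ of $\Fu_{\loc}(z_1)$. Join $z_j$ to a point $p$ of this plaque by a center arc followed by a stable path. Let $e_n$ be the center length plus the stable distance for the image of this path under $g'^{-n}$. By P3 and induction on $n\le T$, the path stays short and
$$e_n\le Cd(g^{-n}z_j,g^{-n}z_1)+Cd(g'^{-n}p,g'^{-n}z_1).$$
The right side decreases at the unstable rates along the orbit of $z_1$, while $e_n$ decreases at most at the center rates. Since $\vartheta$ and the $C^1$ distance from $g$ to $g'$ are small, \eqref{ph} gives $e_0\le C\lambda^T\le C\zeta$. In the same way $w_j$ is within $C\zeta$ of $\Fu_{\loc}(w_1)$. Reversing time, the point $\hat z=g'^{-1}gz_j$ is within $C\zeta$ of $\Fs_{\loc}(w_j)$.

Now $d(z_1,z_1')\le2\zeta$ and $d(w_1,w_1')\le2\zeta$. By P1 there are points
$$z'\in\Fu_{3\vartheta}(z_1'),\qquad w'\in\Fu_{1/2}(w_1'),\qquad\hat z'\in\Fs_{1/2}(w')$$
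within $C\zeta^{\alpha^2}$ of $z_j$, $w_j$ and $\hat z$ respectively. Let $\gamma$ be a center arc through $\hat z'$, and let $z''$ be the point of $\Fs_{\loc}(\gamma)\cap\Fu_{\loc}(z')$. Since $d(z',\hat z')=O(h)$, we have $z''\in\Fu_{4\vartheta}(z_1')$. By T1 for $g'$, the stable plaque of $z''$ meets $\Fu_{1/2}(w_1')$. By P2 it does so at $w'$. Hence $z''$ and $\hat z'$ lie on one stable plaque.

So $z'$ and $\hat z'$ are joined by an unstable leg and a stable leg. By P3, in a chart the center component of $\hat z'-z'$ is $o(|\hat z'-z'|)$. On the other hand $\hat z=\Phi_{t'}^{-1}\Phi_tz_j$, so
$$\hat z-z_j=(t_{i_j}-t'_{i_j})\,(V(z_j)+o(1)).$$
The center component of $V$ is bounded away from zero. Therefore $|t_{i_j}-t'_{i_j}|\le C\zeta^{\alpha^2}=C\rho^{\nu+1}h$.
\end{proof}

The parameters $t$ admitting a test configuration with a given label form a compact set. By Lemma \ref{slice} and Fubini's theorem, its relative measure in $[0,h]^I$ is $O(\rho^{(\nu+1)P})$. Summing over the labels gives $O(\rho^P\zeta^{-2\nu})$, which tends to $0$. By Lemma \ref{test}, for large $m$ some $g_t$ lies outside $\mathcal I_\varepsilon$. \qed

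\subsection{Proof of Theorem \ref{connect}}
As in \cite{GS,SW}, we push along the center. We remove all the jumps of a pseudo-orbit continuously and compensate for them with a single push.

Choose an open neighborhood $U_2$ of $O$ in which the shadowing lemma holds. Take it so small that no unstable disc stays in $\overline{U_2}$ in the future and no stable disc stays there in the past. Choose an open neighborhood $U_1$ of $O$ with $\overline{U_1}\subset U_2\cap f(U_2)$. Let $\chi\ge0$ be smooth, equal to $1$ near $M\setminus U_1$ and to $0$ on a neighborhood $U_0$ of $O$. Put $U=f^{-1}(U_0)$. Let $V$ be a smooth vector field positively transverse to $E^s\oplus E^u$, and let $\phi^t$ be the flow of $\chi V$.

Take interior points $x\in D$ and $y\in D'$, and integers $k,k'\ge1$, with $f^kx,f^{-k'}y\notin\overline{U_2}$. For small $\varepsilon$, join $f^kx$ to $f^{-k'}y$ by an $\varepsilon$-pseudo-orbit. Replace each of its maximal segments in $U_2$ by a true orbit segment shadowing it. We obtain a $C\varepsilon$-pseudo-orbit $x=x_0,\dots,x_n=y$, whose first $k$ steps are exact and whose jumps all land at a definite distance from $U_1$. So there are smooth vector fields $Y_i$, vanishing on $U_1$ and of $C^1$ norm $O(\varepsilon)$, whose flows satisfy $\phi_{Y_i}^1(fx_{i-1})=x_i$. Define
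$$f_i=\phi^t\circ\phi_{Y_i}^{1-s}\circ f,\qquad F_{s,t}=f_n\circ\dots\circ f_1.$$
We will find $t(s)$ and $x(s)\in D$, for $s\in[0,1]$, with
\begin{equation}\label{cont}
F_{s,t(s)}(x(s))\in D',\qquad x(0)=x,\qquad t(0)=0.
\end{equation}
The constants below do not depend on $n$ or $\varepsilon$.

Consider a solution at some $s$, with $t$ small and $x(s)$ near $x$, and let $p_0,\dots,p_n$ be its orbit. The maps $f_i$ preserve the cone fields of $f$. Push $E^u$ and $E^c\oplus E^u$ forward from $p_0$, pull $E^s$ and $E^s\oplus E^c$ back from $p_n$, and intersect. This gives an invariant splitting $G^s_i\oplus G^c_i\oplus G^u_i$ along the orbit, close to that of $f$, with $G^u_0=T_{p_0}D$ and $G^s_n=T_{p_n}D'$. The bundle $G^u$ is uniformly expanded, $G^s$ is uniformly contracted, and the orientation of $G^c$ is preserved.

The linearization of \eqref{cont} is
$$v_i=Df_i\,v_{i-1}+\xi_i,\qquad\xi_i=\dot t\,\chi(p_i)V(p_i)+\partial_sf_i(p_{i-1}),\qquad v_0\in G_0^u,\quad v_n\in G_n^s.$$
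By the choice of supports, $|\partial_sf_i(p_{i-1})|\le C\varepsilon\chi(p_i)$. The center component of the system reads
$$\sum_{i=1}^nc_i\,\xi_i^c=0,$$
where $c_i>0$ is the center derivative from time $i$ to time $n$. The center component of $V$ is positive and bounded below, and $\chi(p_k)=1$. So this equation determines $\dot t$, and $|\dot t|\le C\varepsilon$. Hence $|\xi_i|\le C\varepsilon$ for all $i$. The unstable and stable components then determine $v_0$ and $v_n$, as sums dominated by geometric series. They satisfy $|v_0|,|v_n|\le C\varepsilon$.

Unique solvability means that $(p,t)\mapsto F_{s,t}(p)$, defined on $D\times\mathbb R$, is transverse to $D'$, with complementary dimension. By the implicit function theorem the solution continues in $s$. The parameter $t$ and both end points move with speed $O(\varepsilon)$. So for small $\varepsilon$ they stay in the region where these estimates hold, and the solution reaches $s=1$. Then $g=\phi^{t(1)}\circ f$ satisfies $g^n(x(1))\in D'$ and $g=f$ on $U$. As $\chi V$ is fixed and $t(1)=O(\varepsilon)$, the map $g$ is as $C^r$-close to $f$ as we wish. \qed

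\subsection{Proof of Theorem \ref{main}}
The two alternatives are open and exclude each other. Let $\mathcal U\subset\PH^r_+(M)$ be the set of robustly chain transitive maps. Its complement is the closure of the set of maps with a trapping region. So we must show that alternative (2) is dense in $\mathcal U$. All previous results may also be applied to inverses.

\begin{proposition}\label{generic}
For $f$ in a residual subset $\mathcal R$ of $\mathcal U$, both strong foliations are $f$-minimal, and both $f$ and $f^{-1}$ have crossing pairs.
\end{proposition}

\begin{proof}
Let $B,B'$ range over a countable basis of open sets. By Theorem \ref{connect} with $O=\emptyset$, the open condition that some forward iterate of $B$ meets $B'$ is dense in $\mathcal U$. So generic elements of $\mathcal U$ are transitive.

Next take for $O$ a hyperbolic periodic orbit, for $D$ an unstable disc around a point of $O$ whose backward iterates stay in $U$, and $D'\subset B$. The perturbed map still has $D\subset\Fu(O)$. So the open condition that $\Fu(O)$ meets $B$ is dense. With the Kupka--Smale theorem, it follows that generically $\Fu(O)$ is dense in $M$ for every periodic orbit $O$. By Theorem \ref{nji}, generically there is also no integrable pair, and so there is a crossing pair.

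Let $f$ have these properties, and let $\Lambda$ be an $f$-minimal unstable lamination. Apply Theorem \ref{tri}. If $\Lambda$ contains a periodic orbit $O$, it contains $\Fu(O)$, so $\Lambda=M$. Otherwise some open set is forward asymptotic to $\Lambda$. This set contains a point with dense forward orbit, so again $\Lambda=M$. The same argument applies to $f^{-1}$.
\end{proof}

Let $f\in\mathcal R$ and $\delta>0$. By compactness, every $g$ near $f$ has the following property:
\begin{itemize}
\item[$(*_\delta)$] for each $w\in M$ and each ball $B$ of radius $\delta$, there is $n\ge0$ such that $g^{-n}(\Fs_1(w))$ meets $B$.
\end{itemize}
In particular every stable lamination of $g$ meets every ball of radius $\delta$.

The following construction is a form of the blender mechanism of \cite{BD}; see \cite{LT} for the general $C^r$ theory. Only center expansion is needed here, which permits a direct proof.

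\begin{lemma}\label{sh}
Let $f\in\mathcal R$ have a center-contracting periodic point $p$ and a center-expanding periodic point $q$. Then $f$ is a $C^r$ limit of maps satisfying the hypothesis of Lemma \ref{nest} with $\Lambda=M$ and $e=1$.
\end{lemma}

\begin{proof}
Choose small neighborhoods $U_p,U_q$ of the two orbits. For all $g$ near $f$, the center derivative decays exponentially along orbit segments in $U_p$ and grows exponentially along segments in $U_q$, with uniform constants. Let $\Sigma_g$ be a compact local stable manifold of the continuation of $p$, whose forward iterates stay in $U_p$. It has dimension $\dim E^s+1$.

Since $\Fu$ is $f$-minimal, there is $N$ such that, for all $g$ near $f$ and all $x$, some $g^i(\Fu_1(x))$ with $i\le N$ contains a disc $\Fu_1(w)$ with $w\in\Sigma_g$. Put $A=2K_0\Gamma^N$. It suffices to arrange that each such disc contains a point where $a_n>A$ for some $n$.

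Cover $\Sigma_f$ by finitely many open balls $B_l$ of a small radius $\sigma$, to be fixed below, centered on $\Sigma_f$. For $g$ in a neighborhood $\mathcal W$ of $f$, these balls cover $\Sigma_g$ and each of them meets it. Let $\mathcal G_l$ be the set of $g\in\mathcal W$ for which $\Fu_1(w)$ has the required property for all $w\in\overline{B_l}$. It is open, so it is enough to show that it is dense in $\mathcal W$.

Take $g\in\mathcal W$. By Theorem \ref{connect}, after a perturbation there is a point $\xi$ on the strong unstable leaves of the orbit of $p$ and on the strong stable leaves of the orbit of $q$. Choose $\xi$ on its orbit so that $\xi\notin\overline{U_p\cup U_q}$, and fix $z\in\Sigma_g\cap B_l$. By the inclination lemma there are $z_k\to z$ and $n_k\to\infty$ with $g^{n_k}z_k\to\xi$. Up to time $n_k$ the orbit of $z_k$ stays in $U_p$, except for a bounded number of final steps which follow the past of $\xi$.

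Fix a ball around $\xi$ whose closure misses $\overline{U_p\cup U_q}$ and the other points of the orbit of $\xi$. Compose $g$ with a diffeomorphism supported in this ball which sends $g^{n_k}z_k$ to $\xi$. We get maps $g_k\to g$ in the $C^r$ topology. Under $g_k$, the orbit of $z_k$ spends a long time in $U_p$, makes a transition of bounded length, and then stays in $U_q$ forever.

So the center derivatives $a_j(z_k)$ of $g_k$ first decay exponentially, are $o(1)$ during the transition, and then grow exponentially. Let $n$ be the first time after the transition with $a_n(z_k)>2K_0A$. For large $k$,
$$\sum_{j\le n}a_j(z_k)^\alpha\le C(A),$$
where $C(A)$ does not depend on $\sigma$, $g$ or $\xi$.

By P3 there is a center arc $\gamma$ through $z_k$, of length $C\sigma$, such that $\Fs_1(\gamma)$ meets $\Fu_1(w)$ for every $w\in\overline{B_l}$. If $\sigma$ was chosen small in terms of $C(A)$, then P5 gives $a_n>K_0A$ on $\gamma$. By P4, $a_n>A$ on $\Fs_1(\gamma)$. Hence $g_k\in\mathcal G_l$.
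\end{proof}

Let $\mathcal V\subset\mathcal U$ be open and nonempty. We claim that $\mathcal V$ has a nonempty open subset whose elements $g$ have both strong foliations $g$-minimal.

\medskip
\emph{First case: some element of $\mathcal V$ has periodic points of both types.} Shrinking $\mathcal V$, we may assume that all elements do. By Lemmas \ref{sh} and \ref{nest}, on a smaller open set there are uniform $c,\chi>0$ such that every $\Fu_{R_0}(x)$ contains a point $z$ with $a_n(g^mz)\ge c\exp(\chi n)$ for all $m,n\ge0$. This is the property SH, and we continue as in \cite{PS}.

By P5 there is a uniform $\delta_1>0$ such that a center arc $\gamma$ of length $\delta_1$ through $g^nz$ has $|g^{-n}\gamma|\le C\exp(-\chi n)$. So $g^{-n}(\Fu_1(\gamma))$ shrinks to $z$ as $n\to\infty$. Also $\Fs_1(\Fu_1(\gamma))$ contains a ball of uniform radius $\delta$. Shrink the open set once more, around an element of $\mathcal R$, so that $(*_\delta)$ holds on it.

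Suppose that $g$ in this set has a stable lamination $\Lambda'\ne M$. Its complement $W$ is an open invariant union of stable leaves. It contains an unstable disc of radius $R_0$, hence a point $z$ as above. For large $n$ it contains $\Fu_1(\gamma)$, hence a ball of radius $\delta$. This contradicts $(*_\delta)$. So $\Fs$ is $g$-minimal on this open set. Repeating the argument there for inverses gives an open subset on which $\Fu$ is $g$-minimal too.

\medskip
\emph{Second case: no element of $\mathcal V$ has periodic points of both types.} Hyperbolic periodic points persist. So, after shrinking $\mathcal V$ and possibly passing to inverses, no element of $\mathcal V$ has a center-contracting periodic point. Take $f\in\mathcal V\cap\mathcal R$. By Lemma \ref{unif}, all unstable laminations of all $g$ near $f$ are $(N,\eta)$-crossing, with fixed $N,\eta$. Let $\delta$ be given by Proposition \ref{fill}, and take $g$ so close to $f$ that $(*_\delta)$ holds.

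Let $\Lambda$ be an unstable lamination of $g$. By Proposition \ref{fill}(1), $\Fs_2(\Lambda)$ contains a ball of radius $\delta$. By $(*_\delta)$, $M=\Fs_3(\Lambda)$. Applying $g^n$ gives $M=\Fs_{3\lambda^n}(\Lambda)$ for all $n\geq0$, so $\Lambda=M$.

Now let $D_0$ be the disc of Corollary \ref{floor} for the lamination $M$. Its forward iterates are dense, by what we have just shown. If $\Lambda'\ne M$ were a stable lamination, its complement would therefore meet $D_0$. By Proposition \ref{fill}(2) the complement would contain a ball of radius $\delta$, contradicting $(*_\delta)$. This proves the claim.

\medskip
Finally, shrink the open set of the claim around an element of $\mathcal R$, so that all its elements and their inverses have crossing pairs. By Lemma \ref{minimal}, both strong foliations are minimal for every $g$ in this open set. \qed

\begin{thebibliography}{99}

\bibitem{ACW} A.~Avila, S.~Crovisier and A.~Wilkinson, \emph{Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms}, preprint (2025).

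\bibitem{BC} C.~Bonatti and S.~Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. \textbf{158} (2004).

\bibitem{BD} C.~Bonatti and L.~J.~D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. \textbf{143} (1996).

\bibitem{BDU} C.~Bonatti, L.~J.~D\'iaz and R.~Ures, \emph{Minimality of strong stable and unstable foliations for partially hyperbolic diffeomorphisms}, J. Inst. Math. Jussieu \textbf{1} (2002).

\bibitem{BBI} M.~Brin, D.~Burago and S.~Ivanov, \emph{On partially hyperbolic diffeomorphisms of 3-manifolds with commutative fundamental group}, in Modern dynamical systems and applications, Cambridge Univ. Press, 2004.

\bibitem{CP} S.~Crovisier and R.~Potrie, \emph{Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms}, arXiv:2607.04496 (2026).

\bibitem{CPS} S.~Crovisier, R.~Potrie and M.~Sambarino, \emph{Finiteness of partially hyperbolic attractors with one-dimensional center}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

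\bibitem{GS} S.~Gan and Y.~Shi, \emph{$C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle}, J. Differential Equations \textbf{334} (2022).

\bibitem{Go} N.~Gourmelon, \emph{Adapted metrics for dominated splittings}, Ergodic Theory Dynam. Systems \textbf{27} (2007).

\bibitem{KKO} V.~Kleptsyn, Yu.~Kudryashov and A.~Okunev, \emph{Classification of generic semigroup actions of circle diffeomorphisms}, preprint (2018).

\bibitem{LZ} M.~Leguil and Z.~Zhang, \emph{$C^r$-prevalence of stable ergodicity for a class of partially hyperbolic systems}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{LT} D.~Li and D.~Turaev, \emph{Persistence of heterodimensional cycles}, Invent. Math. \textbf{236} (2024).

\bibitem{PSW} C.~Pugh, M.~Shub and A.~Wilkinson, \emph{H\"older foliations}, Duke Math. J. \textbf{86} (1997).

\bibitem{PS} E.~Pujals and M.~Sambarino, \emph{A sufficient condition for robustly minimal foliations}, Ergodic Theory Dynam. Systems \textbf{26} (2006).

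\bibitem{RT} J.~E.~Rocha and A.~Tahzibi, \emph{On the number of ergodic measures of maximal entropy for partially hyperbolic diffeomorphisms with compact center leaves}, arXiv preprint (2021).

\bibitem{SW} Y.~Shi and X.~Wang, \emph{$C^r$-chain closing lemma for certain partially hyperbolic diffeomorphisms}, Ergodic Theory Dynam. Systems \textbf{44} (2024).

\bibitem{TZ} M.~Tsujii and Z.~Zhang, \emph{Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow}, arXiv:2604.18891 (2026).

\end{thebibliography}

\end{document}
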